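\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lb}{\underline L}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\title{Global existence and its failure for systems of quasi-linear wave equations in 3D satisfying the weak null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend the global existence theorem of Hidano and Yokoyama, under the same smallness assumption, to a class of systems with any number of components. This class contains every diagonal quadratic system whose quasi-linear terms are null and whose asymptotic system has uniformly bounded solutions. No stability hypothesis is needed. We then show that the weak null condition alone does not imply global existence, even when only derivatives of the unknowns occur in the nonlinear terms. One counterexample has two components and is of the form considered by Hidano and Yokoyama. Another is semi-linear. For two components and an asymptotic system independent of the direction, the positive and negative results are exactly complementary.
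\end{abstract}

\section{Introduction}

Hidano and Yokoyama \cite{HY} investigated the case $N=2$ of the system
\[
\Box u_i+G_i^{j,\alpha\beta\gamma}(\partial_\gamma u_j)(\partial^2_{\alpha\beta}u_i)
=H_i^{jk,\alpha\beta}(\partial_\alpha u_j)(\partial_\beta u_k),\quad i=1,\dots,N,\tag{1.1}
\]
for $t>0$, $x\in\R^3$, with data in $C_0^\infty(\R^3)$. Here $\Box=\partial_t^2-\Delta$ and $\partial_0=\partial_t$. Repeated indices other than $i$ are summed. The coefficients are real constants with $G_i^{j,\alpha\beta\gamma}=G_i^{j,\beta\alpha\gamma}$ and $H_i^{jk,\alpha\beta}=H_i^{kj,\beta\alpha}$. For $\omega\in S^2$ put $X=(1,-\omega)$ and
\[
g_i^j(\omega)=G_i^{j,\alpha\beta\gamma}X_\alpha X_\beta X_\gamma,\qquad
B_i(\omega;V)=H_i^{jk,\alpha\beta}X_\alpha X_\beta V_jV_k.\tag{1.2}
\]
A quadratic term is \emph{null} if its contribution to (1.2) vanishes identically. Let $Z$ denote any of the translations, rotations, Lorentz boosts and the scaling field. Set $r=|x|$, $T_i=\partial_i+(x_i/r)\partial_t$, and
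\[
W_4(u(t))=\sum_{|a|\le3}\|\partial Z^au(t)\|_{L^2(\R^3)}.
\]
Their main result is as follows.

\begin{theorem}[Hidano--Yokoyama]
Let $N=2$, $0<\delta<1/6$, and assume
\[
g_1^1\equiv g_1^2\equiv g_2^2\equiv0,\qquad B_1\equiv0,\qquad \partial^2B_2/\partial V_2^2\equiv0.\tag{1.3}
\]
If $W_4(u(0))$ is small, then the solution is global, and
$W_4(u_1(t))+(1+t)^{-\delta}W_4(u_2(t))\le CW_4(u(0))$.
\end{theorem}

They also obtained weighted space-time bounds for $T_iZ^au$. Hidano and Zha \cite{HZ} later relaxed the assumptions on the data, still under (1.3).

The role of (1.3) is to ensure the \emph{weak null condition} of Lindblad and Rodnianski \cite{LR}. Regard $V=r\partial_tu$ as a function of $s=\frac12\log r$, $q=r-t$ and $\omega=x/r$. The leading terms of (1.1) give the asymptotic system
\[
\partial_sV_i-g_i^j(\omega)V_j\,\partial_qV_i=B_i(\omega;V).\tag{1.4}
\]
The weak null condition requires that, for all data $V|_{s=0}=\partial_qU_0$ with $U_0\in C_0^\infty(\R\times S^2)$, the solution of (1.4) be global and smooth, and that each of its derivatives grow at most exponentially in $s$.

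The \emph{weak null conjecture} asserts that this condition implies global existence for small data; see \cite[Conjecture 1.1]{DP}. Kadar \cite{Ka} found counterexamples, all of which rely on undifferentiated terms such as $u_1^2$. The version with only differentiated terms is \cite[Conjecture 5.3.2]{K1}. To our knowledge it has remained open; see \cite[\S1.2]{Ka} and \cite[\S1.1]{Yu}. For systems with a scalar principal part, sufficient conditions were given by Alinhac \cite{A1}, by Katayama, Matoba and Sunagawa \cite{KMS}, and by Keir \cite{K1,K2}. The most relevant one here is that of \cite{K2}: the solutions of the asymptotic system should be bounded, and should remain so under exponentially decaying perturbations.

We have two aims: to enlarge the scope of Theorem 1.1, and to decide whether (1.3) can be replaced by the weak null condition itself.

Divide the components into blocks $u=(u^0,\dots,u^p)$, $p\ge0$, and divide $V$ and $B$ accordingly. Call $j$ a \emph{null index} if all quadratic terms in the $j$-th equation are null. We assume the following.
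\begin{itemize}
\item[(A)] $g_i^j\equiv0$, unless $j$ is a null index and $i$ is outside block $0$.
\item[(B)] $B^k$ depends only on $\omega,V^0,\dots,V^k$, and $J^k:=\partial B^k/\partial V^k$ depends only on $\omega,V^0$.
\item[(C)] There is $K_0$ such that, for every $\omega$, every solution of the ordinary differential equation $\partial_sV^0=B^0(\omega;V^0)$ satisfies $|J^k(\omega;V^0(s))|\le K_0|V^0(0)|$ for all $k$ and all $s\ge0$ in its interval of existence.
\end{itemize}

\begin{theorem}
Assume {\rm(A)--(C)}, and let $0<\eta<1/4$. There are $C,\ep_0>0$, depending only on $\eta$ and the coefficients, with the following property. If the data are in $C_0^\infty$ and $\ep:=W_4(u(0))\le\ep_0$, then $(1.1)$ has a unique global smooth solution, and
\[
W_4(u(t))+\sum_{|a|\le3}\|\langle\tau-r\rangle^{-1/2-\eta}TZ^au\|_{L^2((0,t)\times\R^3)}\le C\ep(1+t)^{C\ep}.\tag{1.5}
\]
If $j$ is a null index, then $u_j$ satisfies $(1.5)$ with $C\ep$ on the right.
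\end{theorem}

Theorem 1.1 is the case $u^0=u_1$, $u^1=u_2$, in which $B^0=0$. The case $p=0$ shows that global existence holds whenever $g\equiv0$ and the solutions of (1.4) satisfy $|V(s)|\le K_0|V(0)|$. Thus, for (1.1), the stability hypothesis of \cite{K2} is unnecessary, and so is the conserved quadratic form of \cite{KMS}. We do not treat the metrics depending on $u$ itself that are allowed in \cite{K1,K2}, nor the weaker weights of \cite{HZ}.

The answer to the second question is negative. Write $Q_0(v)=(\partial_tv)^2-|\nabla v|^2$. For real $\lambda_1,\lambda_2$ with $\lambda_1+\lambda_2=2$, set
\[
m(V)=V_1-V_2,\qquad \ell(V)=\lambda_1V_1+\lambda_2V_2,\qquad Q(V)=m(V)\ell(V).
\]

\begin{theorem}
The system
\[
\Box u_1+\partial_tQ_0(u_1)=Q(\partial_tu),\qquad \Box u_2=Q(\partial_tu)\tag{1.6}
\]
satisfies the weak null condition. Nevertheless, there are radial $\varphi_0,\varphi_1\in C_0^\infty(\R^3;\R^2)$ and $\ep_j\downarrow0$ such that $(1.6)$ has no global smooth solution with data $\ep_j(\varphi_0,\varphi_1)$. The lifespan is at most $\exp(2\ep_j^{-1}\log\ep_j^{-1})$.
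\end{theorem}

For $\lambda_1=\lambda_2=1$, the right-hand sides are $(\partial_tu_1)^2-(\partial_tu_2)^2$. The term $\partial_tQ_0(u_1)$ is null. If it is deleted, then $m(u)$ is a free wave, $\ell(u)$ solves a linear equation, and every solution is global. Hence the asymptotic system does not determine whether small solutions are global. The conjecture also fails without quasi-linear terms.

\begin{theorem}
The semi-linear system
\[
\begin{cases}
\Box u_1=\Box u_2=\Box u_3=0,\\
\Box u_4=(\partial_tu_1)^2-(\partial_tu_2)(\partial_tu_5),\qquad
\Box u_5=(\partial_tu_2)(\partial_tu_4),\\
\Box u_6=-(\partial_tu_4)(\partial_tu_6)+Q_0(u_3)-Q_0(u_6)
\end{cases}\tag{1.7}
\]
satisfies the weak null condition. There are radial $\varphi_0,\varphi_1\in C_0^\infty(\R^3;\R^6)$ and $\ep_j\downarrow0$ such that $(1.7)$ has no global smooth solution with data $\ep_j(\varphi_0,\varphi_1)$.
\end{theorem}

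In both examples (1.4) is an ordinary differential equation whose flow $\Phi_s$ satisfies $|\partial^\gamma_{s,V}\Phi_s(V)|\le C_\gamma e^{C_\gamma|V|s}$ for $|V|\le1$ and all $\gamma$. So the examples also satisfy the variants of the weak null condition that allow decaying data or require a growth rate $O(\ep)$.

Our last theorem shows how the two kinds of results fit together.

\begin{theorem}
Let $N=2$, and suppose that $(1.1)$ satisfies the weak null condition.

{\rm(i)} If $g\not\equiv0$, then $(1.3)$ holds, possibly after exchanging $u_1$ and $u_2$.

{\rm(ii)} If $g\equiv0$ and $B$ is independent of $\omega$, then either Theorem $1.2$ applies, or multiplying $u_1,u_2$ by non-zero constants turns the asymptotic system into that of $(1.6)$ for some $\lambda_1,\lambda_2$.
\end{theorem}

Consequently, among two-component weak null asymptotic systems independent of $\omega$, conditions (A)--(C) characterize those for which every choice of null terms gives global existence. We do not obtain a classification when $g\equiv0$ and $B$ depends on $\omega$.

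Let us describe the proofs. For Theorem 1.2 we use Alinhac's ghost weight \cite{A2} in the form developed in \cite{HY}, and integration along outgoing rays as in \cite{KMS,K2}. The new ingredients are Lemma 2.3, which derives stability from boundedness, and an $L^4(S^2)$ transport estimate, which keeps the argument at the level of $W_4$.

In (1.6), the null term separates the speeds of $u_1$ and $u_2$ by about $t^{-2}$. A very short pulse in $u_1$ then leaves $u_2$ behind. It is amplified at the rate $\partial Q/\partial V_1$, which grows like $t^\ep$, and it ends in a crossing of characteristics of the classical type \cite{Lax}.

In (1.7), the asymptotic system first damps $V_6$ by a huge factor and then restores it. A small source acting in between is amplified by that factor. Nirenberg's substitution $u\mapsto e^u$ converts this growth into blow-up.

Section 2 collects the tools, and Sections 3--6 contain the proofs of Theorems 1.2--1.5, in this order.

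\section{Preliminaries}

Put $L=\partial_t+\partial_r$, $\Lb=\partial_t-\partial_r$, $|Z^{\le k}v|=\sum_{|a|\le k}|Z^av|$, and
\[
\E_n(v)=\sum_{|a|\le n}\|\partial Z^av(t)\|_{L^2},\qquad
\D_n(v)=\sum_{|a|\le n}\|\langle t-r\rangle^{-1/2-\eta}TZ^av(t)\|_{L^2}.
\]
The region $2r\ge1+t$ is called the \emph{exterior}, and its complement the \emph{interior}. We write $\|\cdot\|_4$ for the $L^4(S^2)$ norm at fixed $t$ and $r$.

\begin{lemma}
Let $v$ be smooth and compactly supported in $x$. For $(\rho,k)=(2,0),(4,1),(\infty,2)$,
\[
\|(1+t+r)^{1-2/\rho}\langle t-r\rangle^{1/2-1/\rho}v\|_{L^\rho(\R^3)}\le C\|Z^{\le k}v\|_{L^2}.\tag{2.1}
\]
Moreover,
\[
r^{1/2}\|v\|_4\le C\|\nabla v\|_{L^2},\qquad r\|v\|_4\le C\|Z^{\le1}v\|_{L^2},\tag{2.2}
\]
\[
r|Tv|\le C|Z^{\le1}v|.\tag{2.3}
\]
\end{lemma}

For (2.1), due to Klainerman and to Ginibre and Velo, see \cite[Lemma 2.4]{HY}. For (2.2) see \cite[(3.16), (3.19)]{Si}, and for (2.3) see \cite[(3.26), (3.27)]{HY}. With the Sobolev embedding on $S^2$ we get
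\[
r^{1/2}\bigl(|Z^{\le2}v|+\|Z^{\le3}v\|_4\bigr)+r\bigl(|\partial Z^{\le1}v|+\|\partial Z^{\le2}v\|_4\bigr)\le C\E_3(v).\tag{2.4}
\]
By (2.1) and H\"older's inequality, if $|b|\le k$, $|c|\le l$ and $|b|+|c|\le k+l-2$, then
\[
\|(\partial Z^bv)(\partial Z^cw)\|_{L^2}\le C(1+t)^{-1}\E_k(v)\E_l(w).\tag{2.5}
\]
For the norm over the interior, $(1+t)^{-1}$ may be replaced by $(1+t)^{-3/2}$.

Define $\mathcal N=\sum|TZ^bu||\partial Z^cu|$ in the exterior and $\mathcal N=\sum|\partial Z^bu||\partial Z^cu|$ in the interior. The sums run over $|b|,|c|\le3$ with $|b|+|c|\le4$. We have $\partial_\alpha=T_\alpha+X_\alpha\partial_t$, where $T_0=0$. Hence any null term in $\partial Z^bu$ and $\partial Z^cu$, for such $b,c$, is $O(\mathcal N)$. We also recall that applying $Z$ to a null term produces null terms \cite[Lemma 2.1]{HY}.

\begin{lemma}
$\|\mathcal N\|_{L^2}\le C(1+t)^{-3/2}\E_3(u)^2+C(1+t)^{-1+\eta}\E_3(u)\D_3(u)$.
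\end{lemma}

\begin{proof}
In the interior use (2.5). In the exterior, for $|c|\le1$, apply (2.1) to $\partial Z^cu$; this gives the second term. For $|c|=2$, use $\|TZ^bu\|_4\le Cr^{-3/2}\E_3$ and $H^1(S^2)\subset L^4(S^2)$. For $|c|=3$, use $|TZ^bu|\le Cr^{-3/2}\E_3$. The last two bounds follow from (2.3) and (2.4).
\end{proof}

The next lemma rests on Alekseev's variation of constants \cite{Ale}. The point is to pull the perturbed solution back to $s=0$.

\begin{lemma}
Assume {\rm(C)}, and let $24K_0\nu\le1$. Suppose that $\partial_sV=B^0(\omega;V)+f$ on $[0,s_1]$, with $|V(0)|\le\nu$ and $|f(s)|\le\nu e^{-s/2}$. Then on $[0,s_1]$
\[
|J^k(\omega;V(s))|\le5K_0\nu\quad\text{for all }k,\qquad |V(s)|\le5\nu e^{5K_0\nu s}.
\]
\end{lemma}

\begin{proof}
Let $\Phi_s$ be the flow of $B^0$. Since $B^0(V)=\frac12J^0(V)V$, condition (C) gives $|\Phi_s(Y)|\le|Y|e^{K_0|Y|s}$ for $s\ge0$. Also $\Phi_{-s}(Y)=-\Phi_s(-Y)$, so the flow is complete.

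Put $Y(s)=\Phi_{-s}(V(s))$. Then $Y'(s)=[D\Phi_s(Y(s))]^{-1}f(s)$. The matrix $D\Phi_s(Y)$ is the fundamental matrix of a linear system whose coefficient $J^0(\Phi_\sigma(Y))$ is bounded by $K_0|Y|$. Its inverse therefore has norm at most $e^{K_0|Y|s}$. As long as $|Y|\le6\nu$, we get $|Y'|\le\nu e^{-s/4}$. Hence $|Y|\le5\nu$ throughout. Now apply (C) to $V(s)=\Phi_s(Y(s))$.
\end{proof}

For the blow-up results, a \emph{datum} is a pair $D=(\partial_tu,\partial_ru)|_{t=0}$ of smooth functions of $r$ with compact support in $(0,4]$. It determines radial $C_0^\infty$ Cauchy data through $u(0,r)=-\int_r^\infty\partial_ru$.

\begin{lemma}
Let $D_0$ be a datum. Suppose that, for every compact interval $I\subset(1,2)$ and every integer $k\ge1$, there are $\ep\in(0,1/k)$, an integer $n$, a number $\nu>0$, and a datum $D$ supported in $I$ with $\|D\|_{C^k}\le2^{-k}$, with the following property. The datum $\ep(D_0+D+D')$ has no global smooth solution whenever $D'=0$ on $I$ and $\|D'\|_{C^n([\min I,4])}\le\nu$.

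Then there are a datum $D_*$ and $\ep_j\to0$ such that no $\ep_jD_*$ has a global smooth solution.
\end{lemma}

\begin{proof}
Take disjoint intervals $I_1,I_2,\dots$ in $(1,2)$, ordered from left to right. Apply the hypothesis to $(I_j,k_j)$, choosing $k_{j+1}>\max(k_j,n_j)$ with $2^{1-k_{j+1}}\le\nu_j$. Then $D_*=D_0+\sum_jD_j$ is smooth, and $D'=\sum_{i\ge1,\,i\ne j}D_i$ is admissible at the $j$-th step.
\end{proof}

Finally, fix $\psi\in C_0^\infty((0,4))$ such that $f:=-\psi'$ satisfies $0\le f\le1$ on $[1,4]$ and $f=1$ on $[1,3]$. The function $\psi(r-t)/r$ is a free wave for $t\ge0$.

\section{Proof of Theorem 1.2}

Let $\nu=A\ep$, where $A\ge1$ will be chosen later and $\ep$ is small depending on $A$. In this section the constants $C$ do not depend on $A$. We assume that, on some time interval,
\[
\sup_{\tau\le t}\E_3(u(\tau))+\|\D_3(u)\|_{L^2(0,t)}\le\nu(1+t)^{1/10}.\tag{3.1}
\]
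Apply Lemma 2.2 and the Cauchy--Schwarz inequality on dyadic time intervals, as in \cite{HY}. Since $\eta+1/5<1/2$, we obtain
\[
\int_0^t\|\mathcal N\|_{L^2}\,d\tau\le C\nu^2\le\ep.\tag{3.2}
\]
Put $h^{\alpha\beta}=G_i^{j,\alpha\beta\gamma}\partial_\gamma u_j$ and $\Box_i=\Box+h^{\alpha\beta}\partial^2_{\alpha\beta}$. Let $\Lambda_i$ be the sum of $\E_3(u_j)$ over those $j$ for which $g_i^j\not\equiv0$.

\begin{proposition}
For smooth $w$, compactly supported in $x$,
\begin{multline*}
\sup_{\tau\le t}\E_0(w)+\|\D_0(w)\|_{L^2(0,t)}\le C\E_0(w(0))\\
+C\int_0^t\Bigl(\|\Box_iw\|_{L^2}+\Bigl(\frac{\nu}{(1+\tau)^{5/4}}+\frac{\Lambda_i}{1+\tau}\Bigr)\E_0(w)\Bigr)d\tau.\tag{3.3}
\end{multline*}
\end{proposition}

\begin{proof}
Let $\theta=\theta(t-r)$ be bounded, with $\theta'=-\langle t-r\rangle^{-1-2\eta}$. The ghost weight identity \cite[(3.16)--(3.18)]{HY} reads
\[
e^\theta(\Box_iw)\partial_tw=\partial_t(e^\theta\mathcal Q)+\nabla\cdot(\cdots)+e^\theta\bigl(q_1+\tfrac12|\theta'|(|Tw|^2+q_2)\bigr),
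\]
where $\mathcal Q\simeq|\partial w|^2$ and
\begin{align*}
q_1&=\tfrac12(\partial_th^{\alpha\beta})\partial_\alpha w\,\partial_\beta w-(\partial_\alpha h^{\alpha\beta})\partial_\beta w\,\partial_tw,\\
q_2&=-h^{\alpha\beta}\partial_\alpha w\,\partial_\beta w+2X_\alpha h^{\alpha\beta}\partial_\beta w\,\partial_tw.
\end{align*}
In the interior, $|q_1|+|q_2|\le C(1+t)^{-3/2}\E_3(u)|\partial w|^2$. In the exterior, substitute $\partial_\alpha=T_\alpha+X_\alpha\partial_t$ and use (2.1)--(2.4). This gives
\[
|q_1|+|q_2|\le C\Bigl(\frac{\Lambda_i}{1+t}+\frac{\E_3(u)}{(1+t)^{3/2}}\Bigr)|\partial w|^2+\frac{C\E_3(u)}{(1+t)^{1-\eta}}|\theta'|^{1/2}|Tw||\partial w|.
\]
By (3.1), the last term is at most $\frac14|\theta'||Tw|^2+C\nu(1+t)^{-5/4}|\partial w|^2$. Integration gives (3.3).
\end{proof}

\begin{proposition}
In the exterior, for all $k$ and all $|b|\le1$,
\[
r|J^k(\omega;\partial_tu^0)|\le C\nu,\qquad r\|\partial Z^bu^0\|_4\le C\nu(1+t)^{C\nu}.\tag{3.4}
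\]
\end{proposition}

\begin{proof}
Put $V_b=\frac12\Lb(rZ^bu^0)$ and $V=V_0$. By (2.3) and (2.4),
\[
r\partial_\alpha Z^bu^0=X_\alpha V_b+O(r^{-1/2}\E_3(u)).
\]
An outgoing ray enters the exterior at some radius $r_0\ge1/2$, either at $t=0$ or on $2r=1+t$. At that point $|V_b|\le C\nu$, by (2.1) and (3.1). Along the ray let $s=\frac12\log(r/r_0)$, so that $e^{2s}\le2(1+t)$ and
\[
\partial_sV_b=r^2\Box Z^bu^0+\Delta_\omega Z^bu^0.
\]
By (A) and (B), the quasi-linear terms in block $0$ are null, and its non-null terms involve only $u^0$. Hence
\[
\partial_sV=B^0(V)+f_0,\qquad \partial_sV_b=J^0(V)V_b+O(|V|^2)+f_b\quad(|b|=1).\tag{3.5}
\]
The remainders are bounded by $|Z^{\le|b|+2}u|$ and by products $r|Z^{\le b'+1}u||\partial Z^{\le c'}u|$ with $b',c'\le|b|+1$ and $b'+c'\le|b|+2$. Thus (2.4) and (3.1) give
\[
|f_0|+\|f_b\|_4\le Cr^{-1/2}(\E_3+\E_3^2)\le C\nu e^{-s/2}.
\]
Lemma 2.3 yields $|J^k(V)|\le C\nu$ and $|V|\le C\nu e^{C\nu s}$. Gronwall's inequality in $L^4(S^2)$ then yields $\|V_b\|_4\le C\nu e^{C\nu s}$.
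\end{proof}

We now carry out the energy estimate. For $|a|=n\le3$, the function $\Box_iZ^au_i$ is a sum of terms
\[
\tilde G(\partial Z^bu_j)(\partial^2Z^cu_i)\ \ (|c|<n),\qquad \tilde H(\partial Z^bu_j)(\partial Z^cu_l),\qquad |b|+|c|\le n.
\]
Such a term is null if the term of (1.1) from which it arises is null. All null terms, and all terms in the interior, are $O(\mathcal N)$. If $j$ is a null index, then $\Lambda_j=0$, and (3.1)--(3.3) give
\[
\sup_{\tau\le t}\E_3(u_j)+\|\D_3(u_j)\|_{L^2(0,t)}\le C\ep.\tag{3.6}
\]
By (A), it follows that $\Lambda_i\le C\ep$ for all $i$.

Let $e_{k,n}(t)=\sup_{\tau\le t}\E_n(u^k)+\|\D_n(u^k)\|_{L^2(0,t)}$ and $e_{k,-1}=0$. For $i$ in block $k$, the non-null terms in the exterior are of four kinds.

(a) \emph{Quasi-linear terms.} By (A), (2.5) and (3.6), their $L^2$ norms are at most $C\ep(1+t)^{-1}e_{k,n}$.

(b) \emph{Semi-linear terms containing $\partial Z^cu^k$ with $|c|=n$.} Their sum is $J^k(\omega;\partial_tu^0)\partial_tZ^au^k+O(\mathcal N)$, with a factor $\frac12$ if $k=n=0$. By (3.4), the main term has norm at most $C\nu(1+t)^{-1}e_{k,n}$.

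(c) \emph{The other semi-linear terms, for $k\ge1$.} By (B), either both factors belong to lower blocks, or they are $\partial Z^bu^0$ and $\partial Z^cu^k$ with $|c|<n$. By (2.5), the norm is at most $C(1+t)^{-1}\Theta_{k,n}$, where
\[
\Theta_{k,n}=e_{0,3}\,e_{k,n-1}+\sum_{l<k}e_{l,3}^2.
\]

(d) \emph{The other semi-linear terms, for $k=0$.} We may assume $|b|\le|c|<n$, so that $|b|\le1$. Use (3.4) and the inequality $\|v\|_4^2\le C\|v\|_{L^2(S^2)}\|v\|_{H^1(S^2)}$. The norm is at most
\[
C\nu(1+t)^{-1+C\nu}e_{0,n-1}^{1/2}e_{0,n}^{1/2}\le C(1+t)^{-1}(\nu e_{0,n}+\Theta_{0,n}),
\]
where $\Theta_{0,n}=\nu(1+t)^{C\nu}e_{0,n-1}$.

Altogether,
\[
e_{k,n}(t)\le C\ep+C\int_0^t(1+\tau)^{-1}(\nu e_{k,n}+\Theta_{k,n})\,d\tau.
\]
We argue by induction on $(k,n)$ in lexicographic order. The previous steps give $\Theta_{k,n}\le C\nu\ep(1+t)^{C\nu}$. Gronwall's inequality then gives $e_{k,n}\le C\ep(1+t)^{C\nu}$.

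Choose $A$ large, and then $\ep_0$ so small that $C\nu\le1/10$. This improves (3.1) by a factor $\frac12$. The continuity argument and the local existence theorem, as in \cite[\S3]{HY}, give a global solution satisfying (1.5) and (3.6). \qed

\section{Proof of Theorem 1.3}

The asymptotic system of (1.6) is $\partial_sV=Q(V)(1,1)$. Hence $m(V)$ is constant and $\ell(V(s))=\ell(V(0))e^{2m(V)s}$. This proves the weak null condition.

We work only in regions where $\partial u$ stays small and whose inner boundary moves at least as fast as every characteristic. There smooth solutions are unique, and hence radial.

Put $a_i=\Lb u_i$, $b_i=Lu_i$, and $F_i=(b_i-a_i)/r+Q(\partial_tu)$. Then $La_2=\Lb b_2=F_2$. Writing $(a,b)=(a_1,b_1)$, we also have
\[
La+\partial_t(ab)=\Lb b+\partial_t(ab)=F_1.\tag{4.1}
\]
For small $(a,b)$, the characteristic speeds $c_1\approx1$ and $\bar c_1\approx-1$ of (4.1) are the roots of
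\[
(c-1)(1+c+ca)+c(1+c)b=0.
\]
The eigendirection of $c_1$ is $db/da=-c_1b/(1+c_1+c_1a)$. Hence there are smooth Riemann invariants
\[
\xi=a+O(a^2+b^2),\qquad \sigma=b(1+a/2)+O(b^2).
\]
Both $(\partial_t+c_1\partial_r)\xi$ and $(\partial_t+\bar c_1\partial_r)\sigma$ have the form $F_1(1+O(|a|+|b|))$. Moreover, $c_1=1-\sigma(1+a/2)^{-2}+O(\sigma^2)$. As a function of $(\xi,\sigma)$, it therefore satisfies
\[
c_1-1=-\sigma(1+O(|\xi|+|\sigma|)),\qquad \partial_\xi c_1=\sigma(1+O(|\xi|+|\sigma|)).\tag{4.2}
\]

We take as unknown $Y=(V,P)$, where
\[
V=\tfrac r2(\xi,a_2),\qquad P=r^2(\sigma,b_2).
\]
With $c_2=1$ and $\bar c_2=-1$, the equations become
\[
(\partial_t+c_i\partial_r)V_i=\frac{Q(V)}{2r}+\frac{P_i}{2r^2}+\frac{\mathcal R}{r^2},\tag{4.3}
\]
\[
(\partial_t+\bar c_i\partial_r)P_i=-2V_i+Q(V)-\frac{P_i}r+\frac{\mathcal R}r.\tag{4.4}
\]
Here each $\mathcal R$ is a sum of monomials in $Y$ of degree two or three, whose coefficients are smooth functions of $(1/r,Y/r)$. The functions $r^2(c_1-1)$ and $r(\bar c_1+1)$ are sums of monomials of degree one with such coefficients. Also $Lu_i=r^{-2}P_i+r^{-3}\mathcal R$. We put $\hat V=V-u/2$.

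Let $\kappa=5+|\lambda_1|+|\lambda_2|$. Define $\mathbf v\in\R^2$ by $m(\mathbf v)=1$ and $\ell(\mathbf v)=\kappa$; note that $2\mathbf v_1=\kappa+\lambda_2>0$. Let $D_0$ be the datum of $\mathbf v\psi(r-t)/r$.

Fix $I=[r_-,r_+]\subset(1,2)$ and $K\ge1$. For small $\ep$, define $T>0$ by $(1+T)^\ep=1+K\log(1+T)$. Convexity gives
\[
\ep^{-1}\le\log(1+T)\le2\ep^{-1}\log\ep^{-1},\qquad (1+t)^\ep\le1+K\log(1+t)\quad(t\le T).\tag{4.5}
\]
Set
\[
\Sigma=\{0\le t\le T,\ \ r_-+\ep^{1/2}(1-(1+t)^{-1/2})\le q\le5\}.
\]
On $\Sigma$ we have $1+t\le r\le5(1+t)$.

\begin{proposition}
There is $n$ such that the following holds for all small $\ep$. If $\|D'\|_{C^n([r_-,4])}\le\ep$, then the solution with datum $\ep(D_0+D')$ exists on $\Sigma$ and satisfies
\[
|Y|+|\partial_rY|\le C\ep r^{1/20},\qquad |V-\hat V|\le C\ep r^{-1/2}.
\]
On $\Sigma\cap\{q\le2\}$ it also satisfies, with $c>0$,
\[
P_1\le-c\ep,\qquad 4\ep(1+t)^\ep\le\partial_1Q(\hat V)\le C\ep(1+t)^\ep.\tag{4.6}
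\]
\end{proposition}

\begin{proof}
Let $M_j(t)=\sup_{\tau\le t}\|Y(\tau)\|_{C^j}$, where the norm is taken in $r$ over the section of $\Sigma$. Define $M_j^V$ in the same way for $V$. Constants $C$ may depend on $K$ and $n$, while $C_0$ depends only on $\lambda_1,\lambda_2$.

On any fixed time interval, local theory gives $M_n=O(\ep)$. It also shows that $Y$ differs by $O(\ep^2)$ in $C^2$ from the linear solution
\[
V=\ep\mathbf v\bigl(f(q)+\psi(q)/(2r)\bigr),\qquad P=-\ep\mathbf v\psi(q).
\]
Choose $A$ so that the $C^2$ norm of the latter is at most $A\ep/2$ for all $t$, and assume
\[
M_2(t)\le A\ep(1+t)^{1/20}.\tag{4.7}
\]
It suffices to deduce $M_2\le C\ep(1+t)^{1/30}$. Indeed, this improves (4.7) for large $t$, and the linear approximation improves it for bounded $t$. Under (4.7) we have $|c_1-1|\le C\ep r^{-3/2}$, so no characteristic enters $\Sigma$ through its inner boundary. Also $Y=0$ for $q\ge4$.

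\emph{Step 1: the size of $V$.} Integrating $\partial_ru$ gives $|u|\le CM_0/r$, so $|V-\hat V|\le C\ep r^{-1/2}$. The linear term in (4.3) cancels with $Lu_i/2$. Hence
\[
rL\hat V_i=\tfrac12Q(\hat V)+O(\ep^2r^{-1/2}),\qquad \hat V|_{t=0}=\ep f\mathbf v+O(\ep^2).
\]
Solve first for $m(\hat V)$ and then for $\ell(\hat V)$. Since $\ep^2\log T\to0$, we find, uniformly on $\Sigma$ as $\ep\to0$,
\[
m(\hat V)=\ep f(q)+O(\ep^2),\qquad \ell(\hat V)=\ep\bigl(\kappa f(q)+o(1)\bigr)(1+t)^{\ep f(q)}.\tag{4.8}
\]
In particular $|V|\le C_0\ep(1+t)^\ep+C\ep r^{-1/2}$.

\emph{Step 2: the incoming components.} A backward incoming characteristic reaches $q=4$ or $t=0$ within time $2$. Differentiate (4.4) $j\le n$ times and use the standard product estimates in $C^j$. This gives
\[
\|P(t)\|_{C^j}\le C\ep+C(1+t)^\ep M_j^V(t)+C(1+t)^{-1/2}M_j(t).
\]
The last term can be absorbed for large $t$, and it is $O(\ep)$ for bounded $t$. Thus
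\[
M_j\le C\ep+C(1+t)^\ep M_j^V.\tag{4.9}
\]

\emph{Step 3: one derivative.} For $V'=\partial_rV$, (4.3) and (4.7) give
\[
rL\,m(V')=O(\ep r^{-1/2}),\qquad rL\,\ell(V')=m(V)\ell(V')+\ell(V)m(V')+O(\ep r^{-1/2}).
\]
So $m(V')=O(\ep)$. Since also $m(V)=O(\ep)$, we get $M_1\le C\ep(1+t)^{C\ep}$ by Gronwall's inequality and (4.9).

\emph{Step 4: $n$ derivatives.} From (4.3),
\[
|(\partial_t+c_i\partial_r)\partial_r^nV_i|\le C_0r^{-1}|V||\partial_r^nV|+Cr^{-1}M_1^VM_{n-1}^V+Cr^{-3/2}M_n.
\]
Let $\mu_n(t)=\sup_{\tau\le t}\max_i\|\partial_r^nV_i(\tau)\|_{L^\infty}$. The interpolation inequality
\[
M_j\le CM_1^{(n-j)/(n-1)}M_n^{(j-1)/(n-1)}
\]
holds, and likewise for $M_j^V$. With Young's inequality and Step 3, it gives
\[
CM_1^VM_{n-1}^V\le\mu_n+C\bigl(M_1^V+(M_1^V)^n\bigr)\le\mu_n+C\ep(1+t).
\]
By Step 1 and (4.9), we conclude that
\[
\mu_n(t)\le C\ep(1+t)+\int_0^t\Bigl(\frac{1+C_0\ep(1+\tau)^\ep}{1+\tau}+\frac C{(1+\tau)^{5/4}}\Bigr)\mu_n\,d\tau.
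\]
Gronwall's inequality and (4.5) give $\mu_n\le C\ep(1+t)^{2+C_0K}$, and so $M_n\le C\ep(1+t)^{3+C_0K}$. This exponent is independent of $n$. Choose $n$ with $n-1\ge40(3+C_0K)$. Interpolation with Step 3 then gives $M_2\le C\ep(1+t)^{1/30}$, as required.

\emph{Step 5: proof of $(4.6)$.} The second bound follows from (4.8), because $\partial_1Q=\ell+\lambda_1m$. For bounded $t$, the first bound follows from the linear approximation, because $\psi\ge1$ on $[1,2]$. For large $t$ we use $2V_1=\ell(V)+\lambda_2m(V)$. By (4.8), the right-hand side of (4.4) for $i=1$ equals
\[
-\ep f\bigl(\kappa(1+t)^{\ep f}+\lambda_2\bigr)+o(\ep)(1+t)^\ep+O(\ep r^{-1/2}).
\]
The first term is non-positive, and it is at most $-\ep(1+t)^\ep$ for $2\le q\le3$. Integration along the incoming characteristic gives $P_1\le-c\ep$.
\end{proof}

We now add a short pulse. Given $k$, take $K=20k+1$, and put
\[
d=T^{-20},\qquad \mu=T^{-10-K}.
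\]
Let $r_0$ be the midpoint of $I$. Fix $\rho\in C_0^\infty((0,2))$ with $0\le\rho\le1$ and $\rho(1)=1$. Let $D'$ and $Y$ be as in Proposition 4.1, with $D'=0$ on $I$.

Subtract $\mu\rho((r_0-r)/d)$ from $V_1(0,r)$, and leave the other three components of $Y(0)$ unchanged. The new datum is $\ep(D_0+D+D')$, where $D$ is supported in $I$ and does not depend on $D'$. Moreover,
\[
\|D\|_{C^k}\le C\ep^{-1}\mu d^{-k}=C\ep^{-1}T^{-11}\le2^{-k}.
\]
In view of Lemma 2.4 and (4.5), the following proposition completes the proof of Theorem 1.3.

\begin{proposition}
For small $\ep$, the datum $\ep(D_0+D+D')$ has no smooth solution on $[0,T]\times\R^3$.
\end{proposition}

\begin{proof}
Suppose that it has one, and mark its quantities with a tilde. Let $r=\gamma(t)$ be the $c_1$-characteristic of $Y$ issuing from $r_0$. Then $\gamma(t)-t=r_0+O(\ep)$. By (4.2) and (4.6), $c_1>1$ on this curve. Hence $\tilde Y=Y$ for $r\ge\gamma(t)$.

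Evaluate $\lambda(t)=\partial_1Q(\hat V)/(2r)$ on this curve, and put $E(t)=\exp\int_0^t\lambda$. By (4.6), $\ep(1+t)^{\ep-1}\le\lambda\le C$. So $E$ is increasing and $E(T)\ge(1+T)^K$. Define $T_1\in[1,T]$ by $E(T_1)=T^K$. Then $\mu E\le T^{-10}$ on $[0,T_1]$, with equality at $T_1$.

Let $\tilde\gamma$ be the $\tilde c_1$-characteristic issuing from $r_0-d$. Since the solution is smooth, $\delta(t):=\gamma(t)-\tilde\gamma(t)>0$. In the layer $\tilde\gamma\le r\le\gamma$, write $\tilde Y-Y=(\Delta_1,\Delta')$, where $\Delta_1=\tilde V_1-V_1$. Assume that, up to some time not exceeding $T_1$,
\[
\delta\le Td,\qquad |\Delta_1|+|\Delta'|\le T\mu E(t)\quad\text{in the layer}.\tag{4.10}
\]
Recall from (4.5) that $T$ exceeds every fixed power of $1/\ep$.

By (4.2), (4.6) and (4.10), we have $\tilde c_1-1\ge T^{-3}$ in the layer. Therefore the backward characteristics of the other three families reach $\gamma$ or $t=0$ within time $T^{-16}$. There $\Delta'=0$. Along these characteristics, (4.3) and (4.4) show that the derivative of the corresponding component of $\Delta'$ is $O(T|\tilde Y-Y|)$. Since $E$ is increasing, we get
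\[
|\Delta'|\le CT^{-14}\mu E.\tag{4.11}
\]

Next subtract the two equations for $V_1$. The remainders, the difference of the speeds, and the replacement of $V$ by $\hat V$ contribute $O(r^{-3/2})\Delta_1+O(|\Delta'|)$. By (4.10) and (4.11), the quadratic terms in $\tilde Y-Y$, the linear terms in $\Delta'$, and the variation of the coefficient across the layer contribute $O(T^{-8}\mu E)$. Thus
\[
(\partial_t+\tilde c_1\partial_r)\Delta_1=\bigl(\lambda(t)+O(r^{-3/2})\bigr)\Delta_1+O(T^{-8}\mu E).
\]
It follows that $|\Delta_1|\le C\mu E$ in the layer, and that $\Delta_1\le-c\mu E$ on $\tilde\gamma$.

By (4.2) and (4.6), $\partial_\xi c_1\le-c\ep r^{-2}$. Since $\tilde\xi-\xi=2\Delta_1/r$, we have on $\tilde\gamma$
\[
\tilde c_1-c_1\ge c\ep r^{-3}\mu E-C|\Delta'|\ge T^{-4}\mu E.
\]
Also $|\partial_rc_1|\le Cr^{-3/2}$. Therefore
\[
\delta'(t)\le C(1+t)^{-3/2}\delta(t)-T^{-4}\mu E(t).
\]
In particular $\delta\le Cd$. Both bounds in (4.10) are now improved, so they hold up to $T_1$. Finally, $\mu E\ge cT^{-10}$ on $[T_1-1,T_1]$, and hence
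\[
0<\delta(T_1)\le CT^{-20}-cT^{-14}.
\]
This is impossible for small $\ep$.
\end{proof}

\section{Proof of Theorem 1.4}

In the asymptotic system of (1.7), $V_1,V_2,V_3$ are constant. With $z=V_4+iV_5$, the other equations are $\partial_sz=iV_2z+V_1^2$ and $\partial_sV_6=-V_4V_6$. Hence
\[
z(s)=z(0)e^{iV_2s}+V_1^2\int_0^se^{iV_2\sigma}d\sigma,\qquad V_6(s)=V_6(0)e^{-\Gamma(s)},
\]
where
\[
\Gamma(s)=\operatorname{Re}\Bigl(z(0)\int_0^se^{iV_2\sigma}d\sigma\Bigr)+V_1^2\,\frac{1-\cos V_2s}{V_2^2}\ \ge\ -|z(0)|s.
\]
All derivatives of $z$ and $\Gamma$ with respect to $s$ and $V(0)$ grow at most polynomially in $s$, locally uniformly in $V(0)$. This proves the weak null condition.

Given $I$ as in Lemma 2.4, choose $J=[q_1,q_2]$ in its interior. Choose $\psi_2,\psi_3\in C_0^\infty(I)$ such that $\psi_2'=-1$ on $J$, $\psi_3'\le0$ on $J$, $\psi_3(q_1)=1$, and $\psi_3=0$ for $q\ge q_2$. Let $\kappa=1/20$ and
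\[
u_1=\ep\psi(q)/r,\qquad u_2=\kappa\ep^2\psi_2(q)/r,\qquad u_3=\ep^2\psi_3(q)/r.
\]
Give $u_4,u_5,u_6$ zero data. The resulting datum is $\ep(D_0+D)$, where $D_0$ comes from $u_1$, and $D$ is supported in $I$ with $\|D\|_{C^k}=O(\ep)$.

Define $T$ by $\log(1+T)=4\pi/(\kappa\ep^2)$. We consider $t\le T$ and $q\ge1$. For a radial function $v$, put $P=\frac12\Lb(rv)$ and $M=\frac12L(rv)$. Then
\[
2LP=2\Lb M=r\Box v,\qquad r\partial_tv=P+M.\tag{5.1}
\]
Along outgoing rays we use $s=\frac12\log(r/q)$, so that $\partial_s=2rL$.

First take $v=u_4+iu_5$. It solves $\Box v=(\partial_tu_1)^2+i(\partial_tu_2)\partial_tv$ and vanishes for $q\ge4$. Integration along incoming rays gives $|M|\le C\ep^2r^{-1}(1+\sup|P|)$. Since $\partial_tu_2$ is real, we also have $\partial_s|P|\le\ep^2+C\ep^2|M|$. As $s\le2\pi/(\kappa\ep^2)$, it follows that $|P|\le C$ and $|M|\le C\ep^2/r$. For $q\in J$ we therefore have $\partial_sP=i\kappa\ep^2P+\ep^2+O(\ep^4/r)$, and so
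\[
r\partial_tu_4=\kappa^{-1}\sin(\kappa\ep^2s)+O(\ep^4+\ep^2/r).\tag{5.2}
\]
In particular $|\partial_tu_4|\le C\ep^2r^{-3/4}$ for $q\in J$. Let $G=\frac12\int_0^t\partial_tu_4\,d\tau$, the integral being taken along the outgoing ray. By (5.2), for $q\in J$,
\[
G=G_0(t)+O(1),\qquad G_0(t)=\frac{1-\cos\bigl(\frac12\kappa\ep^2\log(1+t)\bigr)}{\kappa^2\ep^2}.
\]
Note that $|G_0'|\le C$ and $G_0(T)=0$.

If (1.7) has a global smooth solution, then $w=1-e^{u_6}$ satisfies $w<1$ and solves the linear equation
\[
\Box w+(\partial_tu_4)\partial_tw=(1-w)F,\qquad F=-Q_0(u_3).\tag{5.3}
\]
We show that the solution of (5.3) exceeds $1$ somewhere. It vanishes for $q\ge q_2$. For $q\in J$ we have
\[
\ep^4r^{-3}|(\psi_3^2)'(q)|\le F\le C\ep^4r^{-3}.
\]
Now take $v=w$ in (5.1), and set
\[
\Lambda(t)=\sup_{\tau\le t,\ q\in J}e^{G_0(\tau)}|P|,\qquad \mathcal I(t)=\ep^4\int_0^te^{G_0(\tau)}(1+\tau)^{-2}d\tau.
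\]
Integration along incoming rays gives, for $q\in J$,
\[
e^{G_0}|rw|\le C\Lambda,\qquad e^{G_0}|M|\le C\ep^2r^{-3/4}\Lambda+C\ep^4r^{-2}e^{G_0}.
\]
Since $2L(e^GP)=e^G(rF-rwF-M\partial_tu_4)$, we obtain
\[
e^GP=\frac12\int_0^te^GrF\,d\tau+O(\ep^4\Lambda+\ep^2\mathcal I).
\]
Hence $\Lambda\le C\mathcal I$, and
\[
e^GP\ge\bigl(c|(\psi_3^2)'(q)|-C\ep^2\bigr)\mathcal I(t).\tag{5.4}
\]

The function $G_0$ attains the value $2/(\kappa\ep)^2$ when $1+t=(1+T)^{1/2}$. Therefore
\[
\mathcal I(T)\ge c\ep^4T^{-1}e^{2/(\kappa\ep)^2}.
\]
On $[T-1,T]$ we have $G=O(1)$ and $\mathcal I(t)\ge\mathcal I(T)/2$. Integrate $\Lb(rw)=2P$ across $J$ along the incoming ray that ends at $(t,r)=(T,T+q_1)$. By (5.4) and $\int_J|(\psi_3^2)'|=1$,
\[
w(T,T+q_1)\ge cT^{-1}\mathcal I(T)\ge c\ep^4\exp\Bigl(\frac{2/\kappa-8\pi}{\kappa\ep^2}\Bigr).
\]
Since $2/\kappa=40>8\pi$, this exceeds $1$ for small $\ep$.

The functions $u_1,\dots,u_5$ and $w$ are obtained by solving linear equations in succession. Hence $w(T,T+q_1)$ depends only on the datum in $[q_1,4]$, and it does so continuously in a $C^n$ norm. The strict inequality $w(T,T+q_1)>1$ therefore persists under the perturbations $D'$ of Lemma 2.4, if $\nu$ is small. That lemma completes the proof. \qed

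\section{Proof of Theorem 1.5}

(i) Fix $\omega$, and replace $q$ by $-q$ in (1.4). The data may be prescribed freely near $q=0$. If $V(0,0)=0$, then $V(s,0)=0$ for all $s$, and $W=\partial_qV(s,0)$ solves $W_i'=-W_i\,g_i^jW_j$. This equation must be globally solvable. Taking $W$ on the coordinate axes gives $g_1^1=g_2^2=0$. Taking $W$ parallel to $(g_1^2,g_2^1)$ gives $g_1^2g_2^1=0$.

Suppose that $g_2^1(\omega)\ne0$. Then $v=g_2^1V_1$ and $w=V_2$ satisfy
\[
v_s=a_1v^2+b_1vw+c_1w^2,\qquad Dw=a_2v^2+b_2vw+c_2w^2,
\]
where $D=\partial_s+v\partial_q$. We claim that $a_1=b_1=c_1=c_2=0$.

Assume first that $c_1\ne0$. By scaling $w$ and, if necessary, replacing $(v,q)$ by $(-v,-q)$, we may take $c_1=2$ and $c_2\ge0$. Choose data with $v=w=-q$ on $[-\delta,0]$, where $\delta$ is small. Since $v_s\ge w^2-Cv^2$, we have $v>0$ for $-\delta\le q<0$.

Label the characteristic of $D$ issuing from $-y$ by $y\in(0,\delta]$, and regard $y$ as a function of $(s,q)$. These characteristics move to the right and cannot reach $q=0$. Hence $\int v\,ds\le y$ along each of them. The function $F=y_s=-vy_q$ satisfies $DF=(v_s/v)F$ and $F|_{s=0}=y$. Therefore
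\[
F\ge\tfrac12ye^{I},\qquad I:=\int_0^s\frac{w^2}v\,ds,
\]
where the integral is taken along the characteristic.

Suppose that $v\le2y$ up to some time. Then $\int v^2\le2y^2$ and $\int|w|\le(yI)^{1/2}$. Gronwall's inequality gives $|w|\le Cye^{I/2}$. Consequently
\[
v_s\le Cy^2e^I\le F=y_s,
\]
and so $v\le y$. The quotient $v/y$ is continuous up to $q=0$. Hence $v\le y$ for all time.

Along a characteristic, $\tilde w=w\exp(-b_2\int v)$ now satisfies $\tilde w\ge y/2+(c_2/2)\int\tilde w^2$. This forces $c_2=0$, and then $w=y+O(y^2)$. The Cauchy--Schwarz inequality gives $I\ge ys^2/4$, so that
\[
|y_q|=F/v\ge\tfrac12e^{ys^2/4}.
\]
Thus the characteristics $y=\delta/2$ and $y=\delta$ are at distance at most $\delta e^{-\delta s^2/8}$, while the values of $w$ on them differ by at least $\delta/4$. This contradicts the exponential bound for $w_q$. Hence $c_1=0$.

Now take data with $v(0,0)=0$, so that $v(s,0)=0$ for all $s$. On $q=0$ we have $w_s=c_2w^2$. Hence $c_2=0$, and $w(s,0)$ equals a constant $w_0$. On the same line,
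\[
\partial_sv_q=b_1w_0v_q,\qquad \partial_sw_q=-v_q(w_q-b_2w_0).
\]
If $b_1\ne0$, choose $w_0=b_1$, $v_q(0,0)=-1$ and $w_q(0,0)\ne b_2w_0$. Then $w_q$ grows doubly exponentially. So $b_1=0$. Finally, $v_s=a_1v^2$ forces $a_1=0$.

We have shown that (1.3) holds at every $\omega$ with $g_2^1(\omega)\ne0$. If $g_2^1\not\equiv0$, it holds on all of $S^2$ by analyticity. The case $g_1^2\not\equiv0$ is symmetric.

(ii) The flow of $B$ is complete, and we may assume $B\ne0$. The cubic form $\det(V,B(V))$ vanishes on some line through the origin. On this line $B(V)$ is parallel to $V$, so completeness forces $B=0$ there. Hence $B(V)=l(V)AV$, with a linear form $l$ and a matrix $A$.

If $A$ has non-real eigenvalues $\alpha\pm i\beta$, then $V(s)=e^{\tau(s)A}V(0)$. A non-constant solution cannot reach $\ker l$, so $|\tau|\le\pi/|\beta|$. Thus $|V(s)|\le C|V(0)|$, and Theorem 1.2 applies with $p=0$.

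If $A$ is invertible with real eigenvalues, completeness forces every eigenvector to lie in $\ker l$. Then $A$ is a Jordan block with eigenvalue $\alpha\ne0$, and $\partial_sl(V)=\alpha\,l(V)^2$. This contradicts completeness.

In the remaining case $A$ has rank one, so $B(V)=l_1(V)l_2(V)e$ with linear forms $l_1,l_2$ and a vector $e$. Completeness gives $l_1(e)l_2(e)=0$, say $l_1(e)=0$. Then $l_1(V)$ is conserved.
\begin{itemize}
\item If $l_2(e)=0$ as well, the Jacobian of $B$ is conserved, and Theorem 1.2 applies with $p=0$.
\item If $e$ lies on a coordinate axis, then (1.3) holds, possibly after exchanging the components.
\item Otherwise, scaling the components makes $e=(1,1)$, $l_1=m$ and $l_2(e)=2$. This is the asymptotic system of (1.6). \qed
\end{itemize}

\end{document}
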